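\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\hA}{\hat{\mathcal A}}
\newcommand{\hB}{\hat{\mathcal B}}
\newcommand{\hC}{\hat{\mathcal C}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ii}{\mathrm i}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\mat}[1]{\begin{pmatrix}#1\end{pmatrix}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Variational cohomology and Whitham hierarchies]{Variational Cohomology and the Dispersive Whitham Hierarchies of the KdV Equation}
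\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Dubrovin's problem on the higher order corrections to Whitham's modulation equations for the KdV hierarchy, with any number of phases. We show that slowly modulated $g$-phase waves have an expansion to all orders which is local in the modulation parameters and free of small denominators. The resulting deformation of the Whitham hierarchy is unique up to Miura type transformations. It consists of flows of the Dubrovin--Zhang hierarchy of the Frobenius manifold of hyperelliptic curves, and its bihamiltonian structure is the average of that of the KdV equation. The proof rests on the variational cohomology of Liu, Wang and Zhang, which we compute where the Poisson pencil degenerates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Solutions of the Korteweg--de Vries (KdV) equation with small dispersion develop zones of rapid oscillations, where they resemble a $g$-phase wave with slowly varying parameters. The leading order equations for these parameters were found by Whitham \cite{Wh} for $g=1$, and by Flaschka, Forest and McLaughlin \cite{FFM} for all $g$; see also \cite{DM,Kr}. They form a hierarchy of hydrodynamic type for the $2g+1$ branch points of a hyperelliptic curve. Dubrovin and Novikov \cite{DN} explained how this hierarchy inherits Poisson brackets from the KdV equation, by a procedure justified in \cite{Ma12}. Dubrovin \cite{Du92,Du96} then recognized it as a part of the Principal Hierarchy of a semisimple Frobenius manifold, the Hurwitz space of such curves.

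There are thus two ways of adding dispersive terms to the Whitham hierarchy. The first is to carry Whitham's asymptotic method to higher orders. The second makes no use of the KdV equation: every semisimple Frobenius manifold has the topological deformation of Dubrovin and Zhang \cite{DZ}, whose flows and bihamiltonian structure are given by differential polynomials \cite{BPS,LWZlin}. Dubrovin raised the problem of connecting the two. One should derive from the original equation a deformation of the Whitham equations and of their Poisson brackets which has the form required in \cite{DZ}, and locate it in the deformation theory of the Frobenius manifold. The problem is recorded in the papers \cite{Ma06,Ma10} of Maltsev.

For $g=1$ the higher corrections can be found from ordinary differential equations, as in \cite{Lu}. Maltsev \cite{Ma06} arranged them into a deformation of the required form, and proved in \cite{Ma10} that for one-phase KdV waves both Poisson brackets survive. To our knowledge this deformation has not been identified with the topological one. For $g\ge2$ its very existence is in question. Each correction solves a linear equation on a torus, with small denominators and resonances \cite{AB,DM,Ma12}, and the scheme of \cite{Ma06} depends on nondegeneracy assumptions.

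Special solutions are better understood. The Riemann--Hilbert method of Deift, Venakides and Zhou \cite{DVZ} gives multi-phase asymptotics for a class of analytic initial data. Borot and Eynard \cite{BE} proposed formal tau functions built from theta functions and the topological recursion, and their KP integrability was proved in \cite{ABDKS}. Since the topological recursion is related to Hurwitz Frobenius manifolds \cite{DNOPS}, these results point to the same answer as ours, and they may offer another route to our existence theorem. They do not discuss local modulation equations for arbitrary data, their uniqueness, or their Poisson brackets.

In this paper we settle the problem for the KdV hierarchy and every $g\ge1$. We prove that the deformed Whitham hierarchy exists to all orders, that it is unique up to Miura type transformations, and that it is given by the topological deformation. We also prove that the two Poisson brackets of the topological deformation are exact averages of the two KdV brackets.

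The main idea comes from the work of Liu, Wang and Zhang \cite{LWZ}. They view a bihamiltonian structure as a pair of odd flows $D_0,D_1$, and study the cohomology of these flows on the space of \emph{all} derivations commuting with $\p_x$, Hamiltonian or not. For a single nondegenerate bracket they show that this variational cohomology is trivial. We compute it for $D_1-\la D_0$ near a point where $\la$ equals a canonical coordinate, and find one class that matters for deformations. It produces a Schr\"odinger operator near each branch point. When the central invariants are $\frac1{24}$, these operators can be glued with the help of the fast phases into a single Schr\"odinger operator, whose potential is the modulated wave. No equation on the torus is ever solved. The odd flows pass through the construction together with the even ones, and this yields the averaging of the brackets.

Several other ideas are borrowed. The homotopy argument in Sect.\,\ref{coh} is standard in Gelfand--Fuks cohomology \cite{Fu}, and similar weight operators occur in \cite{CKS,LWZ}. The reduction to KdV near a canonical coordinate is modeled on Givental's treatment of vertex operators \cite{Gi}. The gluing imitates the matching of local and global parametrices in \cite{DVZ}.

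Sect.\,\ref{ms} contains the definitions and the statements. In Sect.\,\ref{coh} we compute the variational cohomology and deduce a local normal form for any semisimple bihamiltonian structure. Uniqueness is proved in Sect.\,\ref{uni}, existence in Sect.\,\ref{exi}, and the formula for the brackets in Sect.\,\ref{avg}. Sect.\,\ref{con} lists some questions that remain.

\section{Basic notions and main results}\label{ms}

We use the notation of \cite{LWZ}. Let $u^1,\dots,u^n$ be coordinates on a manifold $M$ and $\theta_1,\dots,\theta_n$ the dual odd variables. We write $\p_i=\p/\p u^i$. The jet variables $u^{i,s}$ and $\theta_i^s$ have differential degree $s$, and $\hA$ is the algebra of differential polynomials, completed with respect to this degree. In $\hA^p_d$ the upper index is the degree in the odd variables and the lower one is the differential degree. We put $\cA=\hA^0$. A prime stands for $\p_x$, and $\int F$ is the class of $F$ modulo $\p_x\hA$. The kernel of $\p_x$ consists of the constants. A functional $P=\int F$ with $F\in\hA^p$ defines the derivation
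\[
D_P=\sum_{i,s}\p_x^s\Bigl(\frac{\delta P}{\delta\theta_i}\Bigr)\frac{\p}{\p u^{i,s}}+(-1)^p\p_x^s\Bigl(\frac{\delta P}{\delta u^i}\Bigr)\frac{\p}{\p\theta_i^s},
\]
which does not depend on the choice of coordinates.

Let $P_a=\frac12\int\sum\theta_i\Pi_a^{ij}\theta_j$, $a=0,1$, be a bihamiltonian structure, and put $D_a=D_{P_a}$. Then $D_au^i=\sum_j\Pi_a^{ij}\theta_j$, and the odd derivation
\[
\cD=D_1-\la D_0
\]
has square zero for every $\la$. We always assume that the leading terms of $\Pi_0,\Pi_1$ are the hydrodynamic operators of the contravariant metrics $f^i\delta^{ij}$ and $u^if^i\delta^{ij}$, with $f^i\ne0$ and distinct $u^i$, and that there are no terms of degree $2$. If $\Pi^{ij}_{a,3}(u)$ is the coefficient of $\p_x^3$ in the part of degree $3$, the central invariants \cite{DLZ} are
\begin{equation}\label{ci}
c_i(u^i)=\frac{\Pi^{ii}_{1,3}-u^i\Pi^{ii}_{0,3}}{3(f^i)^2}.
\end{equation}
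A \emph{bihamiltonian flow} is a vector field $X=\int\sum X^i\theta_i$, with $X^i\in\cA_{\ge1}$, which preserves $P_0$ and $P_1$. We identify it with the derivation $D_X$, which commutes with $\cD$.

The Hamiltonian operators of the KdV hierarchy for a field $q$ are
\[
\cP_0=2\p_x,\qquad \cP_1=2q\p_x+q'+\tfrac12\p_x^3 .
\]
The equation
\begin{equation}\label{res}
(\la-q)\cR^2-\tfrac12\cR\cR''+\tfrac14(\cR')^2=\la
\end{equation}
has a unique solution $\cR=\sum_{j\ge0}R_j\la^{-j}$ with $R_0=1$. It satisfies $(\cP_1-\la\cP_0)\cR=0$, and the flows of the hierarchy are
\[
\frac{\p q}{\p t_m}=K_m=\cP_1R_m,\qquad K_0=q',\quad K_1=\tfrac32qq'+\tfrac14q''' .
\]
Put $z=\sqrt\la$. The series $\chi=(z+\frac12\cR')/\cR$ is the unique solution of $\chi'+\chi^2=\la-q$ of the form $z+O(z^{-1})$, and its coefficients are conserved densities of all the flows. For any derivation $Y$ commuting with $\p_x$, the Riccati equation gives
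\begin{equation}\label{varchi}
2z\,Y\chi+(\cR\,Y\chi)'=\cR\,Y(\la-q).
\end{equation}

We next recall the finite-gap solutions \cite{DMN,IM}. Fix $g\ge1$, and let $n=2g+1$ and $M=\{u\in\mathbb R^n\mid u^1>\dots>u^n\}$. The curve $y^2=\prod(\la-u^i)$ has ramification points $e_1,\dots,e_n,\infty$. Choose the canonical basis of cycles in which $a_j$ lies over the gap $[u^{2j+1},u^{2j}]$ and $b_j$ surrounds $[u^{2j},u^1]$. Let $\alpha=(\alpha_1,\dots,\alpha_g)$ be the Abel map based at $\infty$, with $a$-periods $2\pi\ii\delta_{jl}$. Its matrix $\mathsf B$ of $b$-periods is real and negative definite. The function
\[
\Theta(\phi)=\sum_{\ell\in\mathbb Z^g}e^{\frac12\ell\cdot\mathsf B\ell+\ell\cdot\phi}
\]
is positive on the torus $\mathbb T=(\ii\mathbb R/2\pi\ii\mathbb Z)^g$, and
\begin{equation}\label{quasi}
\Theta(\phi+\mathsf B\ell)=e^{-\frac12\ell\cdot\mathsf B\ell-\ell\cdot\phi}\,\Theta(\phi).
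\end{equation}

Let $\Omega_m$ be the Abelian integral with zero $a$-periods whose only pole is at $\infty$, where $\Omega_m=z^{2m+1}+O(z^{-1})$. It is odd in $z$, and its vector of $b$-periods $\om_m$ is purely imaginary. We write
\[
p=\Omega_0=z-\frac{\bar q(u)}{2z}+\cdots,\qquad k=\om_0,\qquad
\Phi_0(\phi,u)=\bar q+2(k\cdot\p_\phi)^2\log\Theta(\phi).
\]
Then $q=\Phi_0(\phi+\sum t_m\om_m,u)$, with $t_0=x$, solves the KdV hierarchy, and
\begin{equation}\label{bloch}
(k\cdot\p_\phi\pm p)^2\psi_\pm=(\la-\Phi_0)\psi_\pm,\qquad \psi_\pm=\frac{\Theta(\phi\pm\alpha)}{\Theta(\phi)} .
\end{equation}
The zeros of $dp$ lie inside the gaps. So near $e_i$ we have $p=p(e_i)+p_i\sqrt{\la-u^i}+\cdots$ with $p_i\neq0$. The Whitham hierarchy \cite{FFM} is
\begin{equation}\label{whit}
\frac{\p u^i}{\p t_m}=\frac{d\Omega_m}{dp}(e_i)\,u^{i,1},\qquad\text{or equivalently}\qquad \frac{\p p}{\p t_m}=\p_x\Omega_m .
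\end{equation}
Here and below, Abelian integrals are differentiated at fixed $\la$. We rely on the following known results.

\begin{Th}\label{known}
\begin{enumerate}
\item[\rm i)] \textup{(\cite{Du92}, \cite[Lecture 5]{Du96})} $M$ is a semisimple Frobenius manifold with canonical coordinates $u^i$ and contravariant metric $f^i=2/p_i^2$. The functions $k_1,\dots,k_g$ belong to a system of flat coordinates, and the flows \eqref{whit} are linear combinations of flows of its Principal Hierarchy.
\item[\rm ii)] \textup{(\cite{DZ,BPS,LWZlin})} The topological deformation of the Principal Hierarchy of a semisimple Frobenius manifold consists of commuting bihamiltonian flows of a structure $(P_0,P_1)$ of the above form, with $c_1=\dots=c_n=\frac1{24}$.
\end{enumerate}
\end{Th}

By its construction, the topological deformation is real on $M$, and its coefficients are holomorphic on every small complex polydisc on which the Frobenius manifold is holomorphic and the $u^i$ are distinct.

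Define $\hB$ and $\cB$ in the same way as $\hA$ and $\cA$, with smooth complex valued functions on $\mathbb T\times M$ as coefficients. Derivations of $\hA$ act on $\hB$ at fixed $\phi$. The mean over $\mathbb T$ is denoted by $\av{\cdot}$.

\begin{Def}\label{def}
A \emph{deformed Whitham hierarchy} consists of a series $\Phi\in\Phi_0+\cB_{\ge1}$ and of derivations
\[
\nabla_m=\tilde\om_m\cdot\p_\phi+X_m,\qquad m\ge0,
\]
of $\cB$. Here $\tilde\om_m\in\om_m+(\cA_{\ge1})^g$, the $X_m$ are derivations of $\cA$ which raise the degree, and $X_0=\p_x$. It is required that
\begin{equation}\label{mod}
[\nabla_0,\nabla_m]=0,\qquad \nabla_m\Phi=K_m(\Phi,\nabla_0\Phi,\nabla_0^2\Phi,\dots).
\end{equation}
An \emph{equivalence} is an automorphism $\Gamma$ of $\cB$ given by a Miura type transformation and a shift of the phases,
\[
u^{i,s}\mapsto\p_x^s(u^i+Z^i),\qquad\phi\mapsto\phi+\rho,\qquad Z^i,\rho_j\in\cA_{\ge1}.
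\]
It acts by $\Phi\mapsto\Gamma\Phi$ and $\nabla_m\mapsto\Gamma\nabla_m\Gamma^{-1}$.
\end{Def}

We write $\tilde k=\tilde\om_0$. On $\hB$ a prime stands for $\nabla_0$, and $\cP_a,\cR,K_m,\chi$ are evaluated by substituting $\Phi$ for $q$ and $\nabla_0$ for $\p_x$.

\begin{Rem}
To recover the usual asymptotic language, multiply the terms of degree $d$ by $\varepsilon^d$ in $\Phi,\tilde k,\tilde\om_1$, and by $\varepsilon^{d-1}$ in $X_1$. A smooth solution of the Whitham equations extends locally to a formal solution of $u_t=X_1u$, by solving linear hyperbolic systems. The equations $S_x=\tilde k$, $S_t=\tilde\om_1$ are then compatible, and $q=\Phi|_{\phi=S/\varepsilon}$ satisfies $q_t=\frac32qq_x+\frac14\varepsilon^2q_{xxx}$ to all orders in $\varepsilon$. The modulation need not be analytic or monotone.
\end{Rem}

Our results are the following three theorems. They hold for every $g\ge1$.

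\begin{Th}\label{thA}
There is a deformed Whitham hierarchy in which $X_m$ is the topological deformation of the flow \eqref{whit}, for all $m$. The coefficients of its series $\Phi$ are real and analytic on $\mathbb T\times M$.
\end{Th}

\begin{Th}\label{thB}
Any two deformed Whitham hierarchies over the same open subset of $M$ are equivalent. This remains true if Definition \ref{def} is restricted to the flows with $m\le g$.
\end{Th}

For $g=1$ only the KdV equation itself is involved. So the one-phase deformation of \cite{Ma06,Ma10} is Miura equivalent to a flow of the topological deformation.

\begin{Th}\label{thC}
For the hierarchy of Theorem \ref{thA}, the odd flows $D_0,D_1$ of the topological deformation extend to derivations of $\hB$ which commute with $\nabla_0$ and satisfy $D_a\phi_j\in\hA^1$. Moreover, there is $\Xi\in\hB^1$ with the following properties.
\begin{enumerate}
\item[\rm i)] The pair $(\Phi,\Xi)$ obeys the odd flows of the KdV hierarchy:
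\[
D_a\Phi=\cP_a\Xi,\qquad D_0\Xi=0,\qquad D_1\Xi=\Xi\,\Xi'.
\]
\item[\rm ii)] $P_a=\frac12\int\av{\Xi\,\cP_a\Xi}$ for $a=0,1$.
\end{enumerate}
\end{Th}

\section{Variational cohomology at the singular points of a pencil}\label{coh}

In this section $(P_0,P_1)$ is any holomorphic bihamiltonian structure of the form fixed in Sect.\,\ref{ms}, with arbitrary $n$ and $c_i$. Coefficients may depend holomorphically on $\la$, and all derivations are linear over the functions of $\la$.

\subsection{The leading term}
Let $D$ be the part of degree $1$ of $\cD$. It is determined by the flat metric
\[
\eta_\la=\sum_i\frac{(du^i)^2}{(u^i-\la)f^i}.
\]
A function of $(u,\la)$ is \emph{flat} if its Hessian in $u$ with respect to $\eta_\la$ vanishes. A point $(u_0,\la_0)$ is \emph{singular} if $\la_0=u_0^i$ for some $i$, and \emph{regular} otherwise. The value $\la_0=\infty$ is regular; near it we replace $\cD$ and $\eta_\la$ by $\la^{-1}\cD$ and $\la\eta_\la$.

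Near a regular point take orthonormal flat coordinates $v^j$, holomorphic in $\la$, with dual odd variables $\sigma_j$. Then
\begin{equation}\label{heis}
Dv^j=\sigma_j',\qquad D\sigma_j=0.
\end{equation}

\begin{Lem}\label{model}
Near a singular point with $\la_0=u_0^i$ there are coordinates $w$ and $v^j$, $j\neq i$, holomorphic in $(u,\la)$, whose dual odd variables $-\xi$ and $\sigma_j$ satisfy \eqref{heis} and
\begin{equation}\label{vir}
Dw=2w\xi'+w'\xi,\qquad D\xi=\xi\xi'.
\end{equation}
The flat functions are the linear combinations of $1,\sqrt w,v^j$ with coefficients depending on $\la$, and
\begin{equation}\label{wlead}
w=\frac2{f^i}(\la-u^i)+O\bigl((\la-u^i)^2\bigr).
\end{equation}
\end{Lem}

\begin{proof}
Substitute $u^i=\la-\zeta^2$. The $i$-th term of $\eta_\la$ becomes $-4\,d\zeta^2/f^i$. So in the coordinates $\zeta$ and $u^j$, $j\ne i$, the metric is holomorphic, nondegenerate, flat and invariant under $\zeta\mapsto-\zeta$. Take normal coordinates centered at $\zeta=0$, $u^j=u_0^j$, along the coordinate directions, scaled so that $\eta_\la=-2(dv^0)^2+\sum_{j\ne i}(dv^j)^2$. They are holomorphic in $\la$. By the symmetry, $v^0$ is odd in $\zeta$ and the other $v^j$ are even, and $(\p v^0/\p\zeta)^2=2/f^i$ at $\zeta=0$. Hence $w=(v^0)^2$ and the $v^j$, $j\neq i$, are holomorphic coordinates in $u$, and \eqref{wlead} holds.

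Where $w\neq0$, the variable dual to $v^0$ is $-2v^0\xi$. Thus $Dv^0=(v^0\xi)'$ and $D(v^0\xi)=0$, which is \eqref{vir}.
\end{proof}

\subsection{The cohomology groups}
We work on the product of a disc in $\la$ and a polydisc centered at the origin of these coordinates. Let $\mathbb K$ be the ring of holomorphic functions on the disc. Let $\Der^p_d$ be the space of derivations of $\hA$ which commute with $\p_x$ and raise the two degrees by $p$ and $d$. The cohomology $H^p_d(\Der)$ of the differential $[D,\cdot\,]$ is the variational Hamiltonian cohomology of \cite{LWZ}, where derivations are written as variational $1$-forms and $p$ is shifted by one. At regular points the next statement is contained in the triviality theorem of that paper.

\begin{Prop}\label{H}
We have $H^0_d(\Der)=0$ for $d\ge1$, and $H^1_d(\Der)=0$ for $d\ge2$ with one possible exception. At a singular point, $H^1_3(\Der)$ is spanned over $\mathbb K$ by the cocycle $C$ given by
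\[
Cw=\xi''',\qquad C\xi=Cv^j=C\sigma_j=0.
\]
\end{Prop}

\begin{proof}
We treat a singular point; at a regular one, omit $w$ and $\xi$. Put $\Delta_h=D-\xi\p_x-h\xi'$. A derivation $X\in\Der^p$ is determined by its values on $w,\xi,v^j,\sigma_j$, which are arbitrary, and
\begin{align*}
[D,X]\sigma_j&=D(X\sigma_j),& [D,X]v^j&=D(Xv^j)-(-1)^p(X\sigma_j)',\\
[D,X]\xi&=\Delta_{-1}(X\xi),& [D,X]w&=\Delta_2(Xw)-(-1)^p(2w\p_x+w')X\xi .
\end{align*}
The derivations with $X\xi=X\sigma_j=0$ form a subcomplex. By the long exact sequence it suffices to prove three claims:
\begin{enumerate}
\item[(a)] $H^p_d(\hA,D)=0$ for $p\le2$ and $d\ge1$;
\item[(b)] $(\hA,\Delta_{-1})$ is acyclic;
\item[(c)] $H^0_d(\hA,\Delta_2)=0$ for $d\ge1$, and $H^1_{\ge2}(\hA,\Delta_2)$ is spanned by $\xi'''$.
\end{enumerate}

Let $\iota=\p/\p\xi'$. Evaluating on the generators, we find
\[
\iota D+D\iota=\mathcal E=\sum_{s\ge0}(s+2)w^{(s)}\frac{\p}{\p w^{(s)}}+(s-1)\xi^{(s)}\frac{\p}{\p\xi^{(s)}},\qquad
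\iota\Delta_h+\Delta_h\iota=\mathcal E+\xi\frac{\p}{\p\xi}-h .
\]
After Taylor expansion in $w$, these operators are diagonal with integer eigenvalues. Division by nonzero integers preserves convergence. So each complex is the direct sum of an acyclic complex and the kernel of the corresponding operator. For $h=-1$ all eigenvalues are positive, which proves (b).

Let $\hC\subset\hA$ consist of the elements that do not involve $w$, $\xi$ or their derivatives. By \eqref{heis} and the Poincar\'e lemma, $H(\hC,D)$ is the exterior algebra over $\mathbb K$ on the $\sigma_j$, which lies in differential degree $0$. The kernel of $\mathcal E$ is the free $\hC$-module on $1,\xi',\xi\xi'',\xi\xi'\xi''$. Since $D\xi'=\xi\xi''$, its cohomology is $H(\hC,D)\oplus\xi\xi'\xi''H(\hC,D)$. This proves (a).

For $h=2$ the kernel is the free $\hC$-module on the eight products $\mathfrak m$ of $w$ or $\xi'''$ with $1$, $\xi$, $\xi'$ or $\xi\xi'$. The derivation $D-\xi\p_x$ kills $\xi$ and $\xi'$, and multiplies $w$ and $\xi'''$ by $2\xi'$. Hence $\Delta_2(\mathfrak mF)=\pm\mathfrak m(D-\xi\p_x)F$ for $F\in\hC$. On the subcomplex of multiples of $\xi$, and on the quotient by it, the differential is therefore $\pm D$ acting on $F$. Their cohomologies are spanned by the spaces $\mathfrak mH(\hC,D)$. In super degree $0$ this leaves only $w$. In super degree $1$ it leaves $w\sigma_j$, $w\xi$ and $w\xi'$, of differential degree at most $1$, and the cocycle $\xi'''$. This proves (c).
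\end{proof}

\subsection{The normal form of the flows}

\begin{Th}\label{normal}
There are $\tilde v^j\in v^j+\cA_{\ge2}$, and at a singular point also $Q\in w+\cA_{\ge2}$, with the following property. If $Y$ is $\cD$ or a bihamiltonian flow, then $Y\tilde v^j\in\p_x\hA$, and
\begin{equation}\label{YQ}
YQ=2Qa_Y'+Q'a_Y-12\,c_i(\la)\,a_Y'''
\end{equation}
for some $a_Y\in\hA$ of the same super degree as $Y$.
\end{Th}

\begin{proof}
The derivation $\cD$ has no part of degree $2$. Its part of degree $3$ is a cocycle, so it equals $\gamma C+[D,Z]$ with $\gamma\in\mathbb K$ and $Z\in\Der^0_2$. Conjugation by $e^Z$ removes the second term. Note that $(D+\gamma C)^2=0$. So if a conjugate of $\cD$ differs from $D+\gamma C$ only in degrees $\ge d$, with $d\ge4$, then the difference in degree $d$ is a cocycle. By Proposition \ref{H} a further conjugation removes it.

In the limit we get an automorphism of $\hA$ which commutes with $\p_x$ and carries $D+\gamma C$ to $\cD$. It need not come from a Miura type transformation. Let $\tilde v^j,\tilde\sigma_j,Q,\tilde\xi$ be the images of $v^j,\sigma_j,w,\xi$; the corrections have degree at least $2$. Then
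\begin{equation}\label{DQ}
\cD\tilde v^j=\tilde\sigma_j',\qquad \cD Q=2Q\tilde\xi'+Q'\tilde\xi+\gamma\tilde\xi''' .
\end{equation}

To find $\gamma$, compare the coefficients of the monomial $\theta_i^3$ in the second equation, on the hypersurface $\la=u^i$. There $w=0$, and \eqref{wlead} gives $\p_jw=-2\delta_{ij}/f^i$ and $\p\xi/\p\theta_i=f^i/2$. On the left, the part of degree $2$ of $Q$ contributes a multiple of $u^i-\la$. By \eqref{ci} the left side is thus $-6c_if^i$, while the right side is $\gamma f^i/2$. So $\gamma=-12c_i(\la)$.

Now let $Y$ be a bihamiltonian flow. It commutes with $\cD$ and has positive degree. Since $H^0_d(\Der)=0$ for $d\geq1$, induction on the degree gives $Y=\cD Z+Z\cD$ for a derivation $Z$ of super degree $-1$ that commutes with $\p_x$. As $Z$ kills $\cA$, applying it to \eqref{DQ} gives the result with $a_Y=Z\tilde\xi$.
\end{proof}

\subsection{Deformed Casimirs}
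To fix densities we use the energy operator (cf.\ \cite{LZ})
\[
\mathsf E(F)=F-\sum_i\sum_{s>t\ge0}u^{i,s-t}(-\p_x)^t\frac{\p F}{\p u^{i,s}},\qquad \p_x\mathsf E(F)=\sum_iu^{i,1}\frac{\delta F}{\delta u^i}.
\]
For $F\in\cA_d$, integration by parts gives $\int\mathsf E(F)=(1-d)\int F$. So for $d\ge2$ the operator $\mathsf E/(1-d)$ is a projector of $\cA_d$. Its kernel is $\p_x\cA_{d-1}$, and it kills every element whose variational derivatives vanish. A series is \emph{normalized} if its components of degree $\ge2$ lie in the images of these projectors.

\begin{Lem}\label{cas}
Let $h$ be a holomorphic flat function on an open set, which may contain singular points and points with $\la=\infty$. There is a unique normalized $\tilde h\in h+\cA_{\ge2}$ with $\cD\tilde h\in\p_x\hA^1$. Any element of $h+\cA_{\ge2}$ with the latter property lies in $\tilde h+\p_x\cA_{\ge1}$. For a bihamiltonian flow $X$, the components of degree $\ge2$ of $X\tilde h$ are total derivatives.
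\end{Lem}

\begin{proof}
Locally $h$ is a $\mathbb K$-linear combination of $1$ and the $v^j$. Take the same combination of $1$ and the $\tilde v^j$, and normalize it. By Theorem \ref{normal} this has the stated properties with respect to $\cD$ and $X$.

Let $F$ be the lowest component of the difference of two normalized solutions. Near a regular point $\int\sum\sigma_j'\,\delta F/\delta v^j=0$. So each $\delta F/\delta v^j$ is killed by $\p_x$, and it vanishes because its degree is positive. Hence $F=0$. This proves uniqueness and the second assertion. The local solutions therefore glue. So do the primitives, since $\p_x$ is injective on $\hA^1$ and on $\cA_{\ge1}$.
\end{proof}

By uniqueness, the map $h\mapsto\tilde h$ is linear over the functions of $\la$ and commutes with analytic continuation.

\section{Uniqueness of the deformed Whitham hierarchy}\label{uni}

\subsection{The quasi-momentum}
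We return to the manifold of hyperelliptic curves. The integral $\p_jp$ has zero $a$-periods and vanishes at $\infty$. Near $e_i$,
\begin{equation}\label{sing}
\p_jp=-\tfrac12\delta_{ij}\,p_i\,(\la-u^i)^{-1/2}+\text{a power series in }\sqrt{\la-u^i},
\end{equation}
and there are no other poles.

\begin{Lem}\label{qm}
\begin{enumerate}
\item[\rm i)] $\p_i\bar q=p_i^2$, the vector $\p_ik$ is nonzero, and $\sum_i\p_ip=-\p_\la p$.
\item[\rm ii)] The functions $p,k_1,\dots,k_g$ are flat.
\item[\rm iii)] $\sum_i(u^i-\la)f^i\,\p_ik\,\p_ip=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
By Riemann's bilinear relation the residues of $\p_ip\,dp$ add up to zero, so $\p_i\bar q=p_i^2$. If $\p_ik=0$, then $\p_ip$ is a meromorphic function with one simple pole, which is impossible for $g\ge1$. The integral $p$ is invariant under a common shift of $\la$ and the $u^i$, and is homogeneous of degree $\frac12$ in $(\la,u)$. This completes i), and shows that $E=\sum(u^i-\la)\p_i$ satisfies $E(p)=\frac12p$ and $E(p_i)=0$.

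For $i\ne j$ we have
\[
\p_i\p_jp=\frac{\p_jp_i}{p_i}\p_ip+\frac{\p_ip_j}{p_j}\p_jp,
\]
because the difference has no poles, has zero $a$-periods and vanishes at $\infty$. So the Hessian of $p$ is diagonal. Next, $\mathcal L_E\eta_\la=\eta_\la$, and the form $\eta_\la(E,\cdot)=\frac12d\bar q$ is closed. Hence the covariant derivative of $E$ is half the identity, and the contraction of the Hessian with $E$ is the differential in $u$ of $E(p)-\frac12p=0$. As no component of $E$ vanishes, $p$ is flat. So are its periods $k_j$.

By ii), the sum in iii) depends only on $\la$. Near $\infty$ it is odd in $z$ and homogeneous of degree $0$, so it is zero.
\end{proof}

\begin{Lem}\label{sep}
Regard $p$ as a series in $z^{-1}$.
\begin{enumerate}
\item[\rm i)] If $N^j$ are differential operators in $\p_x$ of finite order with coefficients in $\cA$, and $\sum_jN^j(\p_jp)=0$, then all $N^j$ vanish.
\item[\rm ii)] If $Z^j\in\cA_d$ with $d\ge1$, and $\int\sum_jZ^j\p_jp=0$, then $Z^j=V^j(u)u^{j,1}$ for some functions $V^j$.
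\end{enumerate}
\end{Lem}

\begin{proof}
For fixed values of the jet variables, the identities below continue analytically in $\la$ to the points $e_i$. In i), let $r$ be the maximal order of the $N^j$. By \eqref{sing}, the coefficient of $(\la-u^i)^{-r-1/2}$ is a nonzero multiple of $(u^{i,1})^r$ times the coefficient of $\p_x^r$ in $N^i$. So the latter vanishes for every $i$.

In ii), take the variational derivative with respect to $u^l$:
\[
\sum_{j,s}(-\p_x)^s\Bigl(\frac{\p Z^j}{\p u^{l,s}}\p_jp\Bigr)+\sum_jZ^j\p_j\p_lp=0 .
\]
Let $r$ be the highest order of a jet variable occurring in some $Z^j$, and look at the coefficient of $(\la-u^i)^{-r-1/2}$. If $r\ge2$, we get $\p Z^i/\p u^{l,r}=0$ for all $i,l$, a contradiction. If $r=1$, we get $u^{i,1}\p Z^i/\p u^{l,1}=\delta_{il}Z^i$, which is the claim.
\end{proof}

\begin{Lem}\label{erg}
A smooth function on $\mathbb T\times M$ killed by $k\cdot\p_\phi$ does not depend on $\phi$. The kernel of $\nabla_0$ on $\hB$ consists of the constants. The same holds over any connected open subset of $M$.
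\end{Lem}

\begin{proof}
The $k_j$ are independent functions, so they are rationally independent for a dense set of $u$. This gives the first claim. If $\nabla_0F=0$, the lowest component of $F$ is therefore independent of $\phi$. It is constant because $\p_x\av F=0$. Subtract it and repeat.
\end{proof}

\subsection{Proof of Theorem \ref{thB}}
We need some classical facts about the stationary flows \cite{DMN}. The vectors $\om_0,\dots,\om_{g-1}$ form a basis of $\mathbb C^g$. So $\om_g+\sum_{m<g}\mu_m\om_m=0$ for unique $\mu_m(u)$, and $q(x)=\Phi_0(\phi+xk,u)$ solves the Novikov equation
\begin{equation}\label{nov}
K_g+\sum_{m<g}\mu_mK_m=0,
\end{equation}
an ordinary differential equation of order $2g+1$ with constant leading coefficient. On this solution $K_0,\dots,K_{g-1}$ are linearly independent functions of $x$. Finally, the coefficients of $\prod(\la-u^i)$ are universal polynomials in $\mu$ and $q(0),\dots,q^{(2g)}(0)$.

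It follows that the complexified differential of the map
\begin{equation}\label{chart}
(\phi,u)\mapsto\bigl(\mu,q(0),\dots,q^{(2g)}(0)\bigr)
\end{equation}
is bijective. Indeed, both sides have dimension $3g+1$. A vector in the kernel has no $u$-component, so it is $\sum_{m<g}r_m\om_m\cdot\p_\phi$. The corresponding variation $\sum r_mK_m$ of $q$ solves the linearization of \eqref{nov} with zero initial data. Hence all $r_m$ vanish.

Suppose that two deformed Whitham hierarchies have the same $\Phi$, $\tilde\om_m$ and $X_mu^i$ in degrees less than $d$. This holds for $d=1$. Let $\varphi$, $\beta_m$ and $Y_m^i$ be the components of degree $d$ of the differences. We remove them by an equivalence with $Z$ and $\rho$ of degree $d$. The composition of these equivalences over all $d$ converges degree by degree, which will prove the theorem.

\emph{Step 1.} The conservation laws of the KdV hierarchy give $\nabla_m\chi=\nabla_0J_m$, where the coefficients of $J_m$ are polynomials in $\Phi,\Phi',\dots$. Averaging, we get $X_m\av\chi=\p_x\av{J_m}$. The series $\av\chi$ and $\av{J_m}$ of the two hierarchies agree below degree $d$. By \eqref{bloch}, the part of degree $0$ of $\chi$ is $p+k\cdot\p_\phi\log\psi_+$, with mean $p$. Comparing the terms of degree $d$, we find $\sum_iY_m^i\p_ip=0$. So $Y_m^i=0$ by Lemma \ref{sep}.

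\emph{Step 2.} Fix the values of $u$ and of the jet variables, and let $\tau$ be a parameter with $\tau^2=0$. Since $Y_m^i=0$, the part of degree $d$ of the difference of the equations \eqref{mod} says that, for every $\phi$,
\begin{equation}\label{inf}
q=(\Phi_0+\tau\varphi)\Bigl(\phi+\sum_mt_m(\om_m+\tau\beta_m)\Bigr)
\end{equation}
solves the KdV flows under consideration. The vector $\om_g+\tau\beta_g$ is a linear combination of the $\om_m+\tau\beta_m$ with $m<g$. So $q$ solves an equation \eqref{nov} whose constants are perturbed by multiples of $\tau$, independently of $\phi$. By the property of \eqref{chart}, there are unique vectors $\rho(\phi)$ and $Z(\phi)$ such that these constants are $\mu(u+\tau Z)$ and, at $t_1=t_2=\dots=0$,
\[
q(x)=\Phi_0\bigl(\phi+\tau\rho+xk(u+\tau Z),\,u+\tau Z\bigr).
\]
They are smooth in $(\phi,u)$, and are polynomials of degree $d$ in the jet variables.

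Translating $x$ by $x_0$ in \eqref{inf} amounts to replacing $\phi$ by $\phi+x_0(k+\tau\beta_0)$. The uniqueness of $\rho$ and $Z$ therefore gives
\[
k\cdot\p_\phi Z=0,\qquad k\cdot\p_\phi\rho=\sum_iZ^i\p_ik-\beta_0 .
\]
By Lemma \ref{erg}, $Z$ does not depend on $\phi$. Averaging shows that the right side of the second equation is zero, so $\rho$ does not depend on $\phi$ either. Thus $Z^i,\rho_j\in\cA_d$, and
\[
\varphi=\rho\cdot\p_\phi\Phi_0+\sum_iZ^i\p_i\Phi_0,\qquad\beta_0=\sum_iZ^i\p_ik .
\]

\emph{Step 3.} The equivalence defined by $(Z,\rho)$ changes nothing below degree $d$. In degree $d$ it adds $\varphi$ to $\Phi$, adds $\beta_0$ to $\tilde k$, and leaves $X_mu^i$ unchanged. So we may assume that $\varphi=0$ and $\beta_0=0$. Then \eqref{inf} gives $\beta_m\cdot\p_\phi\Phi_0=0$ for all $m$. The linear independence of $K_0,\dots,K_{g-1}$ forces $\beta_m=0$. \qed

\medskip
The following consequence will let us glue local solutions.

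\begin{Prop}\label{rigid}
Two deformed Whitham hierarchies with the same derivations $\nabla_m$ and the same functional $\int\av\chi$ have the same $\Phi$.
\end{Prop}

\begin{proof}
Let $\Gamma$, given by $(Z,\rho)$, be an equivalence between them. It commutes with $\nabla_0$, so $\Gamma\tilde k=\tilde k+\p_x\rho$. It also commutes with averaging, so it preserves $\int\av\chi$. If $Z\ne0$, Lemma \ref{sep} shows that its lowest component is $V^iu^{i,1}$. The part of degree $1$ of the equation for $\tilde k$ then reads $\sum V^iu^{i,1}\p_ik=0$, which contradicts $\p_ik\neq0$. So $Z=0$, and then $\rho=0$.
\end{proof}

\section{Construction of the modulated wave}\label{exi}

From now on $(P_0,P_1)$ and $X_m$ are given by the topological deformation. Fix $u_0\in M$ and a small $r>0$, and put
\[
V=\{u\in\mathbb C^n:|u^i-u_0^i|<\tfrac r2\},\quad U_i=\{|\la-u_0^i|<r\},\quad U_\infty=\{\la\in\mathbb C:|\la-u_0^i|>\tfrac r2\text{ for all }i\}.
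\]
We choose $r$ so that the discs $U_i$ are disjoint, and so that on $V\times U_i$ Theorem \ref{normal} holds and $w$ vanishes only for $\la=u^i$. In this section the coefficients of elements of $\hB$ are holomorphic on
\[
\mathcal N=\{(\phi,u)\in(\mathbb C/2\pi\ii\mathbb Z)^g\times V\mid\Theta(\phi)\ne0\}.
\]

\subsection{The frequencies}
Lemma \ref{cas} applies to the flat functions $k_j$ on the whole of $V\times\mathbb P^1$. By Liouville's theorem the series $\tilde k_j$ do not depend on $\la$. Hence there are unique $\kappa_a$ with components in $\hA^1$, and unique $\tilde\om_m\in\om_m+(\cA_{\ge1})^g$, such that
\[
D_a\tilde k=\p_x\kappa_a,\qquad X_m\tilde k=\p_x\tilde\om_m .
\]
In degree $1$ the second equation follows from \eqref{whit}. This defines the derivations $\nabla_m$. We extend $D_a$ to $\hB$ by $D_a\phi=\kappa_a$. All these derivations commute with $\nabla_0$. We still have $\cD^2=0$, because $\p_x\cD^2\phi=\cD^2\tilde k=0$.

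In what follows $Y$ runs over $\nabla_0,\nabla_1,\dots$ and $\cD$. Apply Lemma \ref{cas} to the multivalued function $p$ on $V\times U_\infty$. We get $\tilde p$ and series $\Omega_Y$ with
\begin{equation}\label{flux}
Y\tilde p=\p_x\Omega_Y,\qquad \Omega_{\nabla_m}\in\Omega_m+\cA_{\ge1},\qquad\Omega_{\cD}\in\hA^1 .
\end{equation}
In particular $\Omega_{\nabla_0}=\tilde p$ and $\cD\Omega_\cD=0$. The flat function $z(p-z)$ is holomorphic at $\la=\infty$, and so is its deformation. Therefore each $\Omega_Y/z$ is a Laurent series in $\la^{-1}$, and
\begin{equation}\label{atinf}
\Omega_{\nabla_m}/z=\la^m+O(\la^{-1}),\qquad\Omega_\cD/z=O(1).
\end{equation}

Continuation along a loop in $U_\infty$ replaces $(\alpha,\Omega_m)$ by $\pm(\alpha,\Omega_m)+(\mathsf B\ell+2\pi\ii\ell',\ell\cdot\om_m)$ for some $\ell,\ell'\in\mathbb Z^g$. By linearity it acts on $\Omega_Y$ by
\begin{equation}\label{mono}
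\Omega_Y\mapsto\pm\Omega_Y+Y(\ell\cdot\phi).
\end{equation}

By a \emph{connection} we mean a family $A=(A_Y)$ of traceless $2\times2$ matrices over $\hB$, depending on $\la$. An invertible matrix $G$ over $\cB$ acts on connections by
\[
(G\cdot A)_Y=\text{the traceless part of }(YG)G^{-1}+GA_YG^{-1}.
\]
This is a group action in which scalar matrices act trivially. Let $J=\diag(1,-1)$, and write $\Omega J$ for the connection $(\Omega_YJ)$.

\subsection{The connection away from the branch points}
Consider the matrix
\[
G=\mat{\psi_+&\psi_-\\(k\cdot\p_\phi+p)\psi_+&(k\cdot\p_\phi-p)\psi_-}.
\]
Continue all the integrals from $\infty$ to $e_i$ along some path. This path and its image under the hyperelliptic involution form a cycle. So for some $\ell,\ell'\in\mathbb Z^g$,
\begin{equation}\label{half}
2\alpha(e_i)=\mathsf B\ell+2\pi\ii\ell',\qquad2\Omega_m(e_i)=\ell\cdot\om_m .
\end{equation}
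The function $p-\frac12\ell\cdot k$ is flat and odd in $\zeta=\sqrt{\la-u^i}$. By Lemma \ref{model} it is $\sqrt w$ times a function of $\la$. Since $p_i^2=2/f^i$, formula \eqref{wlead} shows that, for a suitable branch of the root,
\begin{equation}\label{sqrtw}
\sqrt w=p-\tfrac12\ell\cdot k .
\end{equation}

\begin{Lem}\label{outer}
\begin{enumerate}
\item[\rm i)] There is a holomorphic invertible matrix $T_i$ on $\mathcal N\times U_i$ such that, up to an invertible scalar factor,
\[
G\,e^{\frac12(\ell\cdot\phi)J}\diag\bigl(1,(-1)^{\ell\cdot\ell'}\bigr)=T_i\mat{1&1\\ \sqrt w&-\sqrt w}.
\]
\item[\rm ii)] $G$ is invertible over $U_\infty$, and the connection $A^\infty=G\cdot(\Omega J)$ is single valued there.
\item[\rm iii)] Near $\infty$ we have $G=\Psi_0\left(\begin{smallmatrix}1&1\\z&-z\end{smallmatrix}\right)$, where $\Psi_0$ is holomorphic in $\la^{-1}$ and $\Psi_0|_{\la=\infty}$ is lower unitriangular.
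\end{enumerate}
\end{Lem}

\begin{proof}
Near $\infty$ the first column of $G$ is $(1+O(z^{-1}),\,z+O(1))^T$, and the second is obtained from it by $z\mapsto-z$. Splitting into even and odd parts gives iii).

Changing the sign of $(\alpha,p)$ interchanges the columns of $G$. By \eqref{quasi}, adding $(\mathsf B\ell+2\pi\ii\ell',\ell\cdot k)$ to $(\alpha,p)$ multiplies $G$ on the right by a scalar times $e^{-(\ell\cdot\phi)J}$. Together with \eqref{mono}, this shows that $A^\infty$ is single valued wherever $G$ is invertible. It also shows that $\det G/(\psi_+\psi_-)$ is a meromorphic function on the curve. Each $\psi_\pm$ has $g$ zeros by Riemann's theorem, and $\det G$ has a simple pole at $\infty$. So $\det G$ has exactly $2g+1$ zeros.

Near $e_i$ let $\mathbf f(\zeta)$ be the first column of $G$, and put $\nu=\ell\cdot(\alpha-\alpha(e_i))$, which is odd in $\zeta$. By \eqref{quasi} and \eqref{half}, the second column is $(-1)^{\ell\cdot\ell'}e^{\ell\cdot\phi-\nu}\,\mathbf f(-\zeta)$. So the left side of i) is a scalar times the matrix with columns $e^{\nu/2}\mathbf f(\zeta)$ and $e^{-\nu/2}\mathbf f(-\zeta)$. Write $e^{\nu/2}\mathbf f=\mathbf f_0+\sqrt w\,\mathbf f_1$ with $\mathbf f_0,\mathbf f_1$ even in $\zeta$, and take $T_i=(\mathbf f_0,\mathbf f_1)$.

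In particular $\det G$ vanishes at the $2g+1$ points $e_i$. These zeros are therefore simple, and there are no others. Hence $T_i$ is invertible, and so is $G$ over $U_\infty$.
\end{proof}

\subsection{The connections near the branch points}
Take $Q$ and $a_Y$ from Theorem \ref{normal} on $V\times U_i$, with $a_{\nabla_0}=1$. This is where the value of the central invariants is used: for $c_i=\frac1{24}$, equation \eqref{YQ} becomes
\begin{equation}\label{zc}
YQ=2Qa_Y'+Q'a_Y-\tfrac12a_Y''' .
\end{equation}
Define a connection $A^i$, holomorphic on $V\times U_i$, by
\begin{equation}\label{form}
A^i_Y=\mat{-\frac12a_Y'&a_Y\\ a_YQ-\frac12a_Y''&\frac12a_Y'}.
\end{equation}

\begin{Lem}\label{match}
On the annulus $U_i\cap U_\infty$ we have $A^\infty=(T_i\Upsilon_i)\cdot A^i$, where $\Upsilon_i$ is single valued and equals the identity plus terms of positive degree.
\end{Lem}

\begin{proof}
On the double cover of the annulus, the equation $S^2-\frac12S''/S+\frac34(S'/S)^2=Q$ has a unique solution $S\in\sqrt w+\cA_{\ge2}$. The series $\chi_\pm=\pm S-S'/(2S)$ satisfy $\chi_\pm'+\chi_\pm^2=Q$. The operator $\p_x+2\chi_\pm$ is injective, and by \eqref{zc} it sends both $Y\chi_\pm$ and $(a_Y\chi_\pm-\frac12a_Y')'$ to $YQ$. So these two series are equal. Consequently $YS=(a_YS)'$, and the vectors $\mathbf e_\pm=(1,\chi_\pm)^T$ satisfy
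\[
A_Y^i\mathbf e_\pm=Y\mathbf e_\pm+(a_Y\chi_\pm-\tfrac12a_Y')\mathbf e_\pm .
\]
In other words, $A^i=W\cdot(a_YSJ)$ with $W=(\mathbf e_+,\mathbf e_-)$.

Since $\cD S$ is a total derivative, Lemma \ref{cas} and \eqref{sqrtw} give $S=\tilde p-\frac12\ell\cdot\tilde k+\varrho'$ for a unique $\varrho\in\cA_{\ge1}$. We claim that
\begin{equation}\label{aS}
a_YS=\Omega_Y+Y(\varrho-\tfrac12\ell\cdot\phi).
\end{equation}
Both sides lie in $\hA$ and have derivative $YS$. This settles the case $Y=\cD$. For $Y=\nabla_m$ the difference is a function of $\la$ alone. It equals $a\sqrt w-(\Omega_m-\frac12\ell\cdot\om_m)$, where $a$ is the part of degree $0$ of $a_Y$. This expression is holomorphic on the double cover of the whole of $V\times U_i$, and by \eqref{half} it vanishes whenever $\la=u^i$. Being independent of $u$, it is zero.

Constant diagonal matrices fix diagonal connections. So \eqref{aS} and Lemma \ref{outer} give the stated relation, with
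\[
\Upsilon_i=\mat{1&1\\ \sqrt w&-\sqrt w}e^{-\varrho J}W^{-1}.
\]
Changing the sign of $\sqrt w$ changes the signs of $S$ and $\varrho$, and so leaves $\Upsilon_i$ unchanged.
\end{proof}

\subsection{Proof of Theorem \ref{thA} and of Theorem \ref{thC} i)}
We look for matrices $L$ on $U_\infty\cup\{\infty\}$ and $L_i$ on $U_i$, holomorphic and equal to the identity in degree $0$, such that
\[
L\,T_i\Upsilon_iT_i^{-1}=L_i\quad\text{on }U_i\cap U_\infty,\qquad L|_{\la=\infty}=1 .
\]
In degree $d$ this prescribes the jump $L-L_i$ on each annulus in terms of lower degrees. It is solved by taking for the component of $L$ the sum of the principal parts of the Laurent series of the jumps. By Lemma \ref{match}, the connections $L\cdot A^\infty$ and $(L_iT_i)\cdot A^i$ agree on the annuli. They define one connection $A$, which is entire in $\la$.

Near $\infty$ put $\Psi=L\Psi_0/\sqrt{\det(L\Psi_0)}$. Lemma \ref{outer} iii) gives
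\begin{equation}\label{dress}
A_Y=(Y\Psi)\Psi^{-1}+\frac{\Omega_Y}{z}\,\mathcal M,\qquad\mathcal M=\Psi\mat{0&1\\ \la&0}\Psi^{-1}.
\end{equation}
Since $\Psi|_{\la=\infty}$ is lower unitriangular, we have
\[
\mathcal M=\mat{0&0\\ \la&0}+O(1),\qquad\mathcal M_{12}=\Psi_{11}^2-\la\Psi_{12}^2=1+O(\la^{-1}).
\]
The $(1,2)$ entry of $(Y\Psi)\Psi^{-1}$ is $O(\la^{-1})$ for $Y=\nabla_m$, and is $O(1)$ for $Y=\cD$. By \eqref{atinf} all the $A_Y$ are polynomial in $\la$, and
\[
A_{\nabla_0}=\mat{b&1\\ \la+b_1&-b}
\]
with $b,b_1\in\cB$. Act by $\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$ and absorb this factor into $\Psi$. The properties above are preserved, and now
\[
A_{\nabla_0}=\mat{0&1\\ \la-\Phi&0}.
\]
This defines $\Phi\in\cB$. By \eqref{bloch}, the part of degree $0$ of $A^\infty_{\nabla_0}$ already has this form, with $\Phi_0$ in place of $\Phi$. Hence $\Phi\in\Phi_0+\cB_{\ge1}$.

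By \eqref{dress} we have $\mathcal M'=[A_{\nabla_0},\mathcal M]$ and $\det\mathcal M=-\la$. These relations say that $\mathcal M_{12}$ solves \eqref{res}, so $\mathcal M_{12}=\cR$. Taking polynomial parts in \eqref{dress}, we find
\[
(A_{\nabla_m})_{12}=\sum_{j=0}^mR_j\la^{m-j},\qquad(A_\cD)_{12}=\Xi ,
\]
where $\Xi\in\hB^1$ does not depend on $\la$.

Formulas \eqref{flux} and \eqref{dress} imply the zero curvature equations
\[
YA_{\nabla_0}-A_Y'+[A_{\nabla_0},A_Y]=0,\qquad\cD A_\cD=A_\cD^2 .
\]
The first forces $A_Y$ to have the form \eqref{form}, with $\la-\Phi$ and $(A_Y)_{12}$ in place of $Q$ and $a_Y$, and then gives
\[
Y\Phi=(\cP_1-\la\cP_0)(A_Y)_{12}.
\]
For $Y=\nabla_m$ this is $\nabla_m\Phi=\cP_1R_m=K_m$. For $Y=\cD$ it is $D_a\Phi=\cP_a\Xi$. The $(1,2)$ entry of the second equation is $\cD\Xi=\Xi\,\Xi'$. This proves both statements over $V\cap M$.

It remains to pass to the whole of $M$. The vector $\mathbf g=\Psi\,(1,z)^T$ satisfies $\mathbf g'+\tilde p\,\mathbf g=A_{\nabla_0}\mathbf g$, and its first entry is $\mathbf g_1=1+O(z^{-1})$. So $\tilde p+(\log\mathbf g_1)'$ solves the Riccati equation, and equals $\chi$. Hence
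\begin{equation}\label{H=}
\int\av\chi=\int\tilde p .
\end{equation}
The series $\tilde p$ and the derivations $\nabla_m$ and $D_a$ involve no choices, so they are defined over all of $M$. By Proposition \ref{rigid}, the series $\Phi$ constructed near different points agree on the overlaps. So do the series $\Xi$, because $2\Xi'=D_0\Phi$. Finally, $\tilde p$ has real coefficients and $\tilde\om_m$ has imaginary ones, so the $\nabla_m$ commute with complex conjugation on $\mathbb T\times M$. Proposition \ref{rigid} then shows that $\Phi$ equals its conjugate. \qed

\section{Averaging of the bihamiltonian structure}\label{avg}

We now prove Theorem \ref{thC} ii). Put $H=\int\tilde p$, a series in $z^{-1}$. For $F\in\hB^1$, let $F[H]$ be the result of substituting $\p_x^s(\delta H/\delta u^i)$ for $\theta_i^s$. This operation is $\cB$-linear and commutes with $\nabla_0$.

\begin{Lem}\label{grad}
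$\Xi[H]=-\cR/(2z)$.
\end{Lem}

\begin{proof}
Since $\cD H=0$, the operator $\Pi_1-\la\Pi_0$ annihilates $\delta H/\delta u$. So $(\cD F)[H]=0$ for all $F\in\cA$. Taking $F=\tilde k_j$, we see that $(\cD\phi)[H]$ is killed by $\p_x$, and hence equals its part of degree $0$. This part is $\sum(u^i-\la)f^i\p_ik\,\p_ip$, which vanishes by Lemma \ref{qm}. Therefore
\[
(\cP_1-\la\cP_0)\,\Xi[H]=(\cD\Phi)[H]=0.
\]
The leading coefficient in $z$ of any solution of this equation is killed by $\nabla_0$, so it is constant by Lemma \ref{erg}. Subtracting multiples of $\cR$ repeatedly, we get $\Xi[H]=\gamma(z)\cR$, where $\gamma$ has constant coefficients.

To find $\gamma$, take means in degree $0$. We have $D_0\av\Phi=2\p_x\av\Xi$. The part of degree $0$ of $\av\Phi$ is $\bar q$, and $f^i\p_i\bar q=2$. So the part of degree $0$ of $\av\Xi$ is $\sum\theta_i$, and that of $\av{\Xi[H]}$ is $\sum\p_ip=-\p_\la p$. On the other hand, \eqref{varchi} with $Y=\p_\la$ shows that the part of degree $0$ of $\av\cR$ is $2z\,\p_\la p$. Hence $\gamma=-1/(2z)$.
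\end{proof}

The operator $\cP_a$ is skew-symmetric with respect to $\int\av{\cdot}$, and $\Xi$ is linear in the odd variables. Let $\bar\Pi_a$ be the skew-symmetric operator of the bivector $\frac12\int\av{\Xi\,\cP_a\Xi}$. Averaging commutes with $D_a$. Using Lemma \ref{grad}, then \eqref{varchi} with $Y=D_a$, and then \eqref{H=}, we obtain
\begin{align*}
\int\sum_{i,j}\frac{\delta H}{\delta u^i}\,\bar\Pi_a^{ij}\theta_j
&=\int\av{\Xi[H]\,\cP_a\Xi}=-\frac1{2z}\int\av{\cR\,D_a\Phi}\\
&=\int\av{D_a\chi}=D_aH=\int\sum_{i,j}\frac{\delta H}{\delta u^i}\,\Pi_a^{ij}\theta_j .
\end{align*}
So $\bar\Pi_a-\Pi_a$ annihilates $\delta H/\delta u$. Its lowest homogeneous component is a differential operator of finite order which annihilates $(\p_jp)$, and it vanishes by Lemma \ref{sep}. Hence $\bar\Pi_a=\Pi_a$. \qed

\section{Conclusion}\label{con}

For the KdV hierarchy, Whitham's method continued to all orders and the topological deformation of the Hurwitz Frobenius manifold give the same equations and the same Poisson brackets. In particular, up to Miura type transformations, the higher corrections to the $g$-phase Whitham equations can be computed from the loop equation of \cite{DZ}.

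Three questions are not addressed here. First, our expansions are formal, and we do not prove that they approximate exact solutions. Second, for $g\ge2$ the uniqueness theorem uses the first $g$ nontrivial flows. To obtain it from the KdV equation alone, one would need to control the resonant solutions of the linearized equation on the torus. Third, Theorem \ref{normal} holds for arbitrary central invariants, which suggests that Whitham averaging preserves these invariants for other bihamiltonian hierarchies as well. The Gelfand--Dickey, Toda and Camassa--Holm hierarchies are the natural cases to examine.

\end{document}
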